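\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ot}{\otimes}
\newcommand{\otvn}{\,\overline{\otimes}\,}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Bnorm}[1]{\Big\|#1\Big\|}
\newcommand{\UMD}{\mathrm{UMD}}
\newcommand{\OUMD}{\mathrm{OUMD}}
\newcommand{\QWEP}{\mathrm{QWEP}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\oH}{\omega_{H^\infty}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries The angle of the $H^\infty$ functional calculus on\\ vector valued noncommutative $L^p$-spaces}
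\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the negative generator of any completely positive diffusion semigroup on a hyperfinite von Neumann algebra $M$ has a completely bounded $H^\infty(\Sigma_\theta)$ functional calculus on $L^p(M,E)$ for some $\theta<\frac\pi2$, as soon as $S^p(E)$ is $\UMD$. This condition on $E$ is necessary. We give versions for $\QWEP$ algebras and for symmetric contraction semigroups with values in an arbitrary $\UMD$ Banach space. For scalar coefficients and any semifinite $M$, we show that the angle of the calculus equals the angle of sectoriality. This yields the optimal angle $\arcsin|1-\frac2p|$ on noncommutative $L^p$-spaces.
\end{abstract}

\section{Introduction}

Put $\Sigma_\theta=\{z\in\C\setminus\{0\}:|\arg z|<\theta\}$. Junge, Le Merdy and Xu \cite{JMX} used Rota dilations to obtain a bounded $H^\infty(\Sigma_\theta)$ functional calculus with $\theta<\frac\pi2$ for diffusion semigroups on noncommutative $L^p$-spaces. Arhancet \cite[Theorem 1.4]{Arh1} carried their result over to the vector valued spaces $L^p(M,E)$. He assumes that the semigroup is dilatable and factorizable, and that $E=(OH(I),F)_\alpha$, where $F$ has the operator space $\UMD$ property for the exponent $q$ given by $\frac1p=\frac{1-\alpha}2+\frac\alpha q$. Our first result replaces this interpolation hypothesis by a necessary and sufficient one. On hyperfinite algebras it also removes every dilation hypothesis.

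We consider two classes of semigroups.

\begin{defi}
Let $M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A map $T\colon M\to M$ is called symmetric if it is a normal completely positive contraction with $\tau(T(x)y)=\tau(xT(y))$ for $x,y\in M\cap L^1(M)$. A completely positive diffusion semigroup is a $w^*$-continuous semigroup of symmetric maps.
\end{defi}

Between algebras with normal faithful states, a \emph{Markov map} $T\colon(M,\phi)\to(N,\psi)$ is a unital completely positive map which preserves the states and intertwines the modular groups. Its adjoint is the Markov map defined by $\phi(T^*(y)x)=\psi(yT(x))$.

\begin{defi}[\cite{Arh1}]
A $w^*$-continuous semigroup of Markov maps on $(M,\phi)$ is $\QWEP$-dilatable if $T_t=J^*U_tJ$ for $t\geq0$, where $J$ is a Markov $*$-monomorphism into a $\QWEP$ algebra $(N,\psi)$ and $(U_t)_{t\in\R}$ is a $w^*$-continuous group of Markov automorphisms of $N$.
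\end{defi}

We write $\beta_p(Y)$ for the $\UMD$ constant of a Banach space $Y$, with complex multipliers. Here is the main result.

\begin{thm}\label{main}
Let $1<p<\infty$ and let $E$ be an operator space such that $S^p(E)$ is $\UMD$. Denote by $-A_p$ the generator of $(T_t\ot Id_E)_{t\geq0}$ on $L^p(M,E)$ in each of the following cases.
\begin{enumerate}
\item Let $M$ be hyperfinite and semifinite, and let $(T_t)_{t\geq0}$ be any completely positive diffusion semigroup on $M$. Then $A_p$ has a completely bounded $H^\infty(\Sigma_\theta)$ functional calculus for every
$$\theta>\arccos\frac1{\beta_p(S^p(E))}.$$
\item Let $M$ be a $\QWEP$ algebra with a normal faithful state, let $(T_t)_{t\geq0}$ be a $\QWEP$-dilatable semigroup with $T_t^*=T_t$, and let $E$ be locally-$C^*(\mathbb F_\infty)$. Then $A_p$ has a completely bounded $H^\infty(\Sigma_\theta)$ functional calculus for some $\theta<\frac\pi2$ depending only on $p$ and $E$.
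\end{enumerate}
Conversely, if the heat semigroup on $L^\infty(\R)$ has a completely bounded $H^\infty$ functional calculus on $L^p(\R,E)$ for an operator space $E$, then $S^p(E)$ is $\UMD$.
\end{thm}

The hypotheses of \cite[Theorem 1.4]{Arh1} imply that $S^p(E)$ is $\UMD$, so part 2 contains that theorem. Selfadjointness is not written in its statement, but it is used in its proof and is needed, as the rotation group of $L^\infty(\mathbb T)$ shows. By an unpublished result of Musat reported in \cite{Qiu}, our condition on $E$ is equivalent to the property $\OUMD_p$. We do not use this.

The method also settles the commutative question. Recall that a \emph{symmetric contraction semigroup} on a $\sigma$-finite measure space $\Omega$ is a strongly continuous semigroup of selfadjoint operators on $L^2(\Omega)$ which are contractive for the norms of $L^1(\Omega)$ and $L^\infty(\Omega)$.

\begin{thm}\label{comm}
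Let $X$ be a $\UMD$ Banach space and $1<p<\infty$. The negative generator of any symmetric contraction semigroup has a bounded $H^\infty(\Sigma_\theta)$ functional calculus on $L^p(\Omega;X)$ for every $\theta>\arccos(1/\beta_p(X))$.
\end{thm}

Hyt\"onen \cite{Hyt} and Xu \cite{Xu} obtained an angle below $\frac\pi2$ when $X$ embeds in an interpolation space between a Hilbert space and a $\UMD$ space. For arbitrary $\UMD$ spaces, van Neerven \cite{vN} recently did so for the Walsh and Ornstein--Uhlenbeck semigroups.

Our last principal result gives the exact angle when $E=\C$. Let $\omega(A)$ be the angle of sectoriality of $A$ and $\oH(A)$ the infimum of the angles of its bounded functional calculi. Put $\sigma_p=\arcsin|1-\frac2p|$.

\begin{thm}\label{optimal}
Let $(T_t)_{t\geq0}$ be a completely positive diffusion semigroup on any semifinite von Neumann algebra $M$. Let $1<p<\infty$ and let $-A_p$ be its generator on $L^p(M)$. Then
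$$\oH(A_p)=\omega(A_p)\leq\sigma_p .$$
Moreover $A_p$ has a completely bounded $H^\infty(\Sigma_\theta)$ functional calculus for every $\theta>\sigma_p$.
\end{thm}

The angle $\sigma_p$ is attained by the classical Ornstein--Uhlenbeck semigroup \cite{GMMST}. For commutative $M$, the bound $\oH(A_p)\leq\sigma_p$ is the theorem of Carbonaro and Dragi\v cevi\'c \cite{CD}, and He \cite{He} has found the optimal angle on $L^p(\Omega;\ell^q)$. For noncommutative $M$, the inequality $\omega(A_p)\leq\sigma_p$ is due to Kriegler \cite{Kri}, but the best angle we know of for the calculus was the larger angle $\pi|\frac1p-\frac12|$, obtained through dilations \cite{JMX,JW,Arh2}. We have not found the equality $\oH(A_p)=\omega(A_p)$ for general semigroups of this class in the literature, even when $M$ is commutative.

Theorem \ref{optimal} also gives the optimal angle for $E=OH(I)$ and for algebras with a state. The equality of angles does not extend to general coefficients: it fails on $L^2(\Omega;\ell^q)$. We do not determine the best angle for a general $E$, and we do not know whether dilatability can be dropped from part 2 of Theorem \ref{main}.

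Section 2 collects the results that we quote. Section 3 gives two abstract criteria for an angle below $\frac\pi2$. Theorems \ref{main} and \ref{comm} are proved in Section 4, and Theorem \ref{optimal} in Section 5. Applications and examples are in Section 6.

\section{Preliminaries}

We refer to \cite{Haa,HNVW,KW} for sectorial operators, $R$-boundedness and functional calculus. The operator $A$ has a bounded $H^\infty(\Sigma_\theta)$ calculus if $\norm{f(A)}\leq C\norm f_\infty$ for all $f$ in the algebra $H^\infty_0(\Sigma_\theta)$ of bounded holomorphic functions with polynomial decay at $0$ and $\infty$. The calculus is completely bounded if the same holds for $Id_{S^p}\ot A$. We write $\omega_R(A)$ for the angle of $R$-sectoriality.

On a reflexive space $Y=\ker A\oplus\overline{\Ran A}$, and $f(A)$ vanishes on $\ker A$. So we may restrict to $\overline{\Ran A}$ and assume that $A$ is injective with dense range. If $A$ then has a bounded $H^\infty(\Sigma_\theta)$ calculus, the calculus extends to $H^\infty(\Sigma_\theta)$, and bounded pointwise convergence $f_\eps\to f$ implies $f_\eps(A)\to f(A)$ strongly. We use this with the functions
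$$\rho_\eps(z)=\frac1{1+\eps z}-\frac{\eps}{\eps+z},\qquad 0<\eps<1.$$
They belong to $H_0^\infty(\Sigma_\theta)$ for every $\theta<\pi$ and tend boundedly to $1$ as $\eps\to0$.

\begin{thm}\label{known}
Let $A$ be a sectorial operator on a reflexive space $Y$, with a bounded $H^\infty(\Sigma_\theta)$ calculus for some $\theta<\pi$.
\begin{enumerate}
\item \emph{\cite[Theorem 5.4]{CDMY}} If $A$ is injective, $\oH(A)$ is the infimum of the $\omega\geq0$ such that $\sup_{s\in\R}e^{-\omega|s|}\norm{A^{is}}<\infty$.
\item \emph{\cite[Section 5]{KaW}} If $Y$ is $\UMD$, then $A$ is $R$-sectorial and $\oH(A)=\omega_R(A)$.
\end{enumerate}
\end{thm}

By the spectral radius formula, part 1 says that for every $s>0$
\begin{equation}\label{radius}
s\,\oH(A)=\max\big\{\big|\log|w|\big| : w\in\sigma(A^{is})\big\}.
\end{equation}

The constant $\beta_p(Y)$ is the least $\beta$ such that $\norm{\sum a_kd_k}_{L^p(Y)}\leq\beta\norm{\sum d_k}_{L^p(Y)}$ for all finite $Y$-valued martingale difference sequences and all complex $|a_k|\leq1$. Noncommutative $L^p$-spaces are $\UMD$ with a constant depending only on $p$ \cite{PiX}.

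For hyperfinite semifinite $M$, we use Pisier's spaces $L^p(M,E)$ and the following facts \cite{Pis}. The space $L^p(M)\ot E$ is dense and $\norm{x\ot e}=\norm x_p\norm e$. A normal completely positive contraction $T$ which does not increase the trace induces a contraction $T\ot Id_E$. We have $S^p(L^p(M,E))=L^p(B(\ell^2)\otvn M,E)$. Finally, there is an increasing net of finite dimensional subalgebras of finite trace whose conditional expectations tend strongly to the identity of $L^p(M,E)$.

For $\QWEP$ algebras with a state, $L^p(M,E)$ is Junge's space, as in \cite[Section 2]{Arh1}. The assumption that $E$ is locally-$C^*(\mathbb F_\infty)$ is the standing assumption of that construction. We use only the following properties. The space $L^p(M,E)$ is a closed subspace of an ultrapower of some $S^p_I(E)$, and $L^p(M)\ot E$ is dense in it. Markov maps extend to it with a norm controlled by a constant $d_f(E)$. Replacing $M$ by $M_n\ot M$ gives $S^p_n(L^p(M,E))$, up to normalization.

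We also need operator valued semicircular systems.

\begin{prop}[{\cite[Section 2]{Shl}}]\label{semi}
Let $T$ be a symmetric map on a von Neumann algebra $M$ with a finite trace. There is a finite von Neumann algebra $N\supset M$, with a trace extending that of $M$ and conditional expectation $\E\colon N\to M$, which contains selfadjoint elements $\s_1,\s_2,\dots$ with the following properties. They are free over $M$, they have the same $M$-valued distribution, $\norm{\s_j}\leq2$, and $\E(\s_jx\s_j)=T(x)$ for $x\in M$.
\end{prop}

\section{Imaginary powers}

\begin{defi}
Let $\beta\geq1$. A strongly continuous semigroup $(T_t)_{t\geq0}$ has property $(L_\beta)$ if
$$\Bnorm{\sum_{k=1}^na_k(T_{t_{k-1}}-T_{t_k})}\leq\beta\qquad\text{whenever } 0\leq t_0\leq\dots\leq t_n \text{ and } |a_k|\leq1 .$$
\end{defi}

This is the estimate behind Stein's theorem on multipliers of Laplace transform type \cite{Ste}, which Hyt\"onen \cite{Hyt} extended to $\UMD$ spaces. It gives the classical bound $\norm{A^{is}}\leq\beta/|\Gamma(1-is)|$. The point of the next result is that such bounds improve themselves, because $(A^{is})_{s\in\R}$ is a group.

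\begin{prop}\label{laplace}
Let $-A$ generate a semigroup with property $(L_\beta)$ on a reflexive space $Y$. Then $A$ has a bounded $H^\infty(\Sigma_\theta)$ calculus for every $\theta>\arccos(1/\beta)$, with a constant depending only on $\beta$ and $\theta$.
\end{prop}

\begin{proof}
The semigroup is bounded, and we may assume that $A$ is injective. Let $y\in D(A)$ and $y^*\in Y^*$. Property $(L_\beta)$ bounds the total variation of $t\mapsto\langle T_ty,y^*\rangle$, so
\begin{equation}\label{variation}
\int_0^\infty|\langle AT_ty,y^*\rangle|\,dt\leq\beta\norm y\norm{y^*}.
\end{equation}
Let $\frac\pi2<\nu<\theta<\pi$ and $f\in H_0^\infty(\Sigma_\theta)$. For $\lambda\in\partial\Sigma_\nu\setminus\{0\}$ we have
$$(\lambda-A)^{-1}y=\frac y\lambda-\frac1\lambda\int_0^\infty e^{t\lambda}AT_ty\,dt .$$
Insert this in the Cauchy integral defining $f(A)$. The first term contributes $0$, and \eqref{variation} justifies Fubini's theorem. We get
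$$\langle f(A)y,y^*\rangle=\int_0^\infty a_f(t)\langle AT_ty,y^*\rangle\,dt,\qquad a_f(t)=\frac1{2\pi i}\int f(\lambda)e^{t\lambda}\frac{d\lambda}\lambda ,$$
where the contour runs along $\partial\Sigma_\nu$ from $\infty e^{-i\nu}$ to $\infty e^{i\nu}$. Replacing its part inside the disc $|\lambda|<1/t$ by the arc $\{|\lambda|=1/t,\ |\arg\lambda|\leq\nu\}$ gives $|a_f(t)|\leq C_\nu\norm f_\infty$. Hence $A$ has a bounded $H^\infty(\Sigma_\theta)$ calculus.

Take $f(z)=z^{is}\rho_\eps(z)$ and let $\eps\to0$. Hankel's formula gives
$$\Gamma(1-is)\langle A^{is}y,y^*\rangle=\int_0^\infty t^{-is}\langle AT_ty,y^*\rangle\,dt .$$
Therefore, for $s>0$ and every finite sum $a(t)=\sum_{n\in\mathbb Z}c_nt^{-ins}$,
\begin{equation}\label{trig}
\Bnorm{\sum_nc_n\Gamma(1-ins)A^{ins}}\leq\beta\sup_{t>0}|a(t)| .
\end{equation}

Put $\omega=\oH(A)$. We have $|\Gamma(1\pm is)|^2=\pi s/\sinh(\pi s)$. So \eqref{radius} and \eqref{trig} with a single term give
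$$e^{2\omega s}\frac{\pi s}{\sinh(\pi s)}\leq\beta^2,\qquad s>0 .$$
Letting $s\to\infty$ shows that $\omega<\frac\pi2$.

Now fix $s>0$. By \eqref{radius}, $\sigma(A^{is})$ contains a point $\mu^{is}$ with $|\arg\mu|=\omega$. Since $\operatorname{Re}\mu>0$, we have $\Gamma(1-ins)\mu^{ins}=\int_0^\infty t^{-ins}\mu e^{-t\mu}dt$. The spectral mapping theorem for Laurent polynomials in $A^{is}$, together with \eqref{trig}, gives
$$\Big|\int_0^\infty a(t)\mu e^{-t\mu}\,dt\Big|\leq\beta\norm a_\infty$$
for every $a$ as above. By Fej\'er's theorem and dominated convergence, this extends to all bounded measurable $a$ with $a(e^{2\pi/s}t)=a(t)$. That class is invariant under dilations, so we may assume $|\mu|=1$. Choose $a(t)=e^{it\operatorname{Im}\mu}$ on $I_s=[e^{-\pi/s},e^{\pi/s})$. Then
$$\int_{I_s}e^{-t\cos\omega}dt-\int_{\R_+\setminus I_s}e^{-t\cos\omega}dt\leq\beta .$$
Letting $s\to0$ gives $1/\cos\omega\leq\beta$.

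The hypotheses are stable under $\ell^2$-direct sums. Applying the result to such sums shows that the constant depends only on $\beta$ and $\theta$.
\end{proof}

A dilation to a group gives only angles above $\frac\pi2$ in general. It gives more if it is valid for negative times too.

\begin{prop}\label{group}
Let $(U_t)_{t\in\R}$ be a bounded strongly continuous group on a $\UMD$ space $Z$. Let $-A$ generate a semigroup $(T_t)_{t\geq0}$ on $Y$, and suppose that there are bounded maps $J\colon Y\to Z$ and $Q\colon Z\to Y$ with
$$QU_tJ=T_{|t|},\qquad t\in\R .$$
Then $A$ has a bounded $H^\infty(\Sigma_\theta)$ calculus for some $\theta<\frac\pi2$. The angle and the constant depend only on upper bounds for $\beta_2(Z)$, $\sup_t\norm{U_t}$ and $\norm Q\norm J$.
\end{prop}

\begin{proof}
The space $Y$ embeds in $Z$, so it is reflexive and we may assume that $A$ is injective. By \cite[Corollary 10.9]{KW}, $A$ has a bounded $H^\infty(\Sigma_\nu)$ calculus for some $\frac\pi2<\nu<\pi$. The Coifman--Weiss transference principle and Bourgain's Marcinkiewicz multiplier theorem (\cite{Bou}; see \cite[Sections 8.3 and 10.7]{HNVW}) give, for $b\in L^1(\R)$,
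\begin{equation}\label{marc}
\Bnorm{\int_\R b(t)T_{|t|}\,dt}\leq C\Big(\norm{\hat b}_\infty+\sup_I\operatorname{Var}_I\hat b\Big),
\end{equation}
where $I$ runs over the intervals $\pm[2^k,2^{k+1}]$.

Let $h(u)=\sum c_ne^{inu}$ be a trigonometric polynomial and $g_\eps(z)=\rho_\eps(z)\sum c_nz^{in}$. The function $\xi\mapsto g_\eps(|\xi|)$ and its derivative lie in $L^2(\R)$. So it equals $\hat b_\eps$ for an even $b_\eps\in L^1(\R)$. For $z>0$, Plancherel's theorem gives
$$\int_\R b_\eps(t)e^{-z|t|}dt=\frac2\pi\int_0^\infty g_\eps(zu)\frac{du}{1+u^2}=:f_\eps(z).$$
The right side defines an element of $H_0^\infty(\Sigma_\nu)$. By compatibility with the Hille--Phillips calculus \cite[Section 3.3]{Haa}, $f_\eps(A)=\int b_\eps(t)T_{|t|}dt$. As $\eps\to0$, the functions $f_\eps$ tend boundedly to $\sum c_nz^{in}/\cosh(\pi n/2)$. On $\R_+$, the functions $\rho_\eps$ are bounded by $1$ and have variation at most $2$. So \eqref{marc} yields
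\begin{equation}\label{cosh}
\Bnorm{\sum_n\frac{c_n}{\cosh(\pi n/2)}A^{in}}\leq C'\big(\norm h_\infty+\operatorname{Var}_{[0,2\pi]}h\big).
\end{equation}

Put $\omega=\oH(A)$. By \eqref{radius}, $\sigma(A^i)$ contains a point $e^{\pm\omega+iu_0}$ with $u_0$ real. Take
$$h(u)=\sum_{n=1}^N\Big(1-\frac n{N+1}\Big)\frac{\sin n(u-u_0)}n .$$
This is a Fej\'er mean of a sawtooth function, so $\norm h_\infty\leq\frac\pi2$ and $\operatorname{Var}_{[0,2\pi]}h\leq2\pi$. Apply the spectral mapping theorem to \eqref{cosh} and let $N\to\infty$. We obtain
$$\sum_{n\geq1}\frac{\sinh(n\omega)}{n\cosh(\pi n/2)}\leq\frac{5\pi}2C' .$$
The left side increases with $\omega$ and tends to infinity as $\omega\uparrow\frac\pi2$. Hence $\omega\leq\omega_0<\frac\pi2$, where $\omega_0$ depends only on $C'$. Uniformity of the constant follows by taking $\ell^2$-direct sums.
\end{proof}

\section{Averages of isometries}

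The following lemma is Rota's dilation argument (see \cite{Ste}), written for a random walk on a group of isometries.

\begin{lemma}\label{rota}
Let $Y$ be a $\UMD$ space and $1<p<\infty$. Let $g$ be a random surjective linear isometry of $Y$ which takes finitely many values and has the same law as $g^{-1}$. Let $S$ be its expectation. Then, with $\beta=\beta_p(Y)$,
\begin{equation}\label{discrete}
\Bnorm{\sum_{k=1}^na_k(S^{2k-2}-S^{2k})}\leq\beta\qquad\text{whenever }|a_k|\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_n$ be independent copies of $g$ and put $W=g_1\cdots g_n$. Let $\E_k$ be the conditional expectation given $g_1,\dots,g_{n-k}$. For $y\in Y$ we have $\E_k(Wy)=g_1\cdots g_{n-k}S^ky$. Hence
$$\E\big[W^{-1}\E_k(Wy)\big]=\E\big[g_n^{-1}\cdots g_{n-k+1}^{-1}\big]S^ky=S^{2k}y .$$
So the operator in \eqref{discrete} sends $y$ to $\E\big[W^{-1}\sum a_k(\E_{k-1}-\E_k)(Wy)\big]$. The norm of this vector is at most $\beta\norm{Wy}_{L^p(Y)}=\beta\norm y$.
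\end{proof}

Call a contraction $T$ \emph{$\beta$-admissible} if $(e^{-t(Id-T)})_{t\geq0}$ has property $(L_\beta)$. This passes to invariant subspaces.

\begin{lemma}\label{approx}
Let $T$ be a contraction on a Banach space.
\begin{enumerate}
\item If there are operators $S_\eps$ satisfying \eqref{discrete} with $S_\eps=Id-\eps(Id-T)+O(\eps^2)$ in norm, then $T$ is $\beta$-admissible.
\item Let $(\pi_\alpha)$ be contractive projections tending strongly to $Id$. If each $\pi_\alpha T$ is $\beta$-admissible on $\Ran\pi_\alpha$, then $T$ is $\beta$-admissible.
\item A strongly continuous semigroup of $\beta$-admissible contractions has property $(L_\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality defining $(L_\beta)$ is preserved by strong limits and by rescaling time. For 1, we have $S_\eps^{2\lfloor t/2\eps\rfloor}\to e^{-t(Id-T)}$; apply \eqref{discrete} with $a_k$ constant on blocks. For 2, we have $e^{-t(Id-\pi_\alpha T)}\pi_\alpha\to e^{-t(Id-T)}$ strongly. For 3, use Hille's formula $T_t=\lim_{h\to0}e^{-t(Id-T_h)/h}$.
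\end{proof}

We can always pass to unital maps. If $T$ is symmetric on $M$, put $k=(1-T(1))^{1/2}$ and define
\begin{equation}\label{unital}
\widetilde T(x,y)=\Big(T(x)+\tfrac12k(x+y)k,\ T(y)+\tfrac12k(x+y)k\Big).
\end{equation}
This is a unital symmetric map on $M\oplus M$, and $\widetilde T(x,-x)=(Tx,-Tx)$. So $T$ is $\beta$-admissible whenever $\widetilde T$ is.

The matrix step in the next proof follows K\"ummerer and Maassen \cite{KM}, who realized such semigroups by random unitary conjugations.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part 1.} Put $\beta=\beta_p(S^p(E))$. We claim that $T\ot Id_E$ is $\beta$-admissible on $L^p(M,E)$ for every symmetric map $T$.

First let $M=M_n$ and let $T$ be unital. Write $T(x)=\sum v_jxv_j^*$. By symmetry, also $T(x)=\sum v_j^*xv_j$. Averaging the two formulas and taking real and imaginary parts of the $v_j$ gives
$$T(x)=\sum_{j=1}^ma_jxa_j,\qquad a_j=a_j^*,\qquad\sum_{j=1}^ma_j^2=1 .$$
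Thus $x-T(x)=\frac12\sum_j[a_j,[a_j,x]]$, and
$$S_\eps:=\frac1{2m}\sum_{j=1}^m\sum_\pm\Ad\big(e^{\pm i\sqrt{m\eps}\,a_j}\big)=Id-\eps(Id-T)+O(\eps^2).$$
Unitary conjugations are isometries of $S^p_n(E)$. So the claim follows from Lemmas \ref{rota} and \ref{approx}.

Next let $M$ be finite dimensional, and suppose that its minimal projections have rational trace. By \eqref{unital} we may assume that $T$ is unital. After rescaling $\tau$, there is a unital trace preserving embedding $j\colon M\to M_n$. Then $jTj^*$ is unital and symmetric on $M_n$, and $L^p(M,E)$ is an invariant subspace of $S^p_n(E)$. So the claim holds.

For an arbitrary trace on a finite dimensional $M$, choose a positive central element $d$ close to $1$ such that $\tau(d\,\cdot)$ has rational weights. The map $\norm{d^{-1}}^{-1}d^{-1}T$ is symmetric for this trace. As $d\to1$, this map tends to $T$ and the norms converge. This proves the claim for finite dimensional $M$, and part 2 of Lemma \ref{approx} gives it for hyperfinite $M$.

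The same approximations show that $L^p(M,E)$ is $\UMD$, hence reflexive. Part 3 of Lemma \ref{approx} and Proposition \ref{laplace} now give the bounded calculus. Applying this to $Id\ot T_t$ on $B(\ell^2)\otvn M$ gives the completely bounded one.

\emph{Part 2.} Take adjoints in $T_t=J^*U_tJ$. Since $T_t^*=T_t$ and $U_t^*=U_{-t}$, we get $J^*U_tJ=T_{|t|}$ for all real $t$. Tensor these maps with $Id_E$. By density, $(U_t\ot Id_E)_{t\in\R}$ is a bounded strongly continuous group on $L^p(N,E)$. This space is $\UMD$, being a subspace of an ultrapower of $S^p_I(E)$. So Proposition \ref{group} applies, with data controlled by $p$ and $E$ alone. It applies to $M_n\ot M$ with the same data for every $n$, which gives complete boundedness.

\emph{Converse.} The assumption says that $-d^2/dx^2$ has a bounded $H^\infty$ calculus on $L^p(\R;S^p(E))$. By Guerre-Delabri\`ere's theorem (\cite{Gue}; see \cite[Section 10.5]{HNVW}), boundedness of its imaginary powers on $L^p(\R;Y)$ forces $Y$ to be $\UMD$.
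\end{proof}

\begin{proof}[Proof of Theorem \ref{comm}]
Each $T_t\ot Id_X$ is a contraction of $L^p(\Omega;X)$. As above, it suffices to prove that each of them is $\beta_p(X)$-admissible. Take conditional expectations onto finite families of disjoint sets of finite measure, approximate the weights by rationals, and split the atoms. This reduces us to a Hermitian matrix $T=(t_{jk})$ with $\sum_k|t_{jk}|\leq1$, acting on $\ell^p_n(X)$.

For $j<k$ with $t_{jk}\neq0$, put $\eta=t_{jk}/|t_{jk}|$. Let $g_{jk}$ replace the coordinates $(x_j,x_k)$ by $(\eta x_k,\bar\eta x_j)$. Let $g_j$ change the sign of $x_j$. These maps are isometric involutions, and
$$Id-T=\sum_{j<k}|t_{jk}|(Id-g_{jk})+\sum_j\frac{c_j}2(Id-g_j),\qquad c_j=1-t_{jj}-\sum_{k\neq j}|t_{jk}|\geq0 .$$
So $Id-\eps(Id-T)$ is a convex combination of isometric involutions for small $\eps$. Since $\beta_p(\ell^p_n(X))=\beta_p(X)$, Lemmas \ref{rota} and \ref{approx} apply.
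\end{proof}

For scalar coefficients, hyperfiniteness is not needed. The next result would also follow from the dilation theorem announced by Junge, Ricard and Shlyakhtenko (see \cite{JMP}), to whom the use of semicircular systems in this context is due. We give a direct proof.

\begin{prop}\label{scalar}
Under the hypotheses of Theorem \ref{optimal}, $\oH(A_p)<\frac\pi2$.
\end{prop}

\begin{proof}
Let $\beta$ bound the constants $\beta_p$ of all noncommutative $L^p$-spaces. We show that every symmetric $T$ is $\beta$-admissible on $L^p(M)$; Lemma \ref{approx} and Proposition \ref{laplace} then finish the proof. Using the projections $x\mapsto exe$ with $\tau(e)<\infty$, and then \eqref{unital}, we may assume that $\tau$ is finite and $T$ is unital.

With the notation of Proposition \ref{semi}, put $\alpha_j=\frac12\sum_\pm\Ad(e^{\pm i\sqrt\eps\,\s_j})$. The restriction $S_\eps$ of $\E\alpha_j$ to $L^p(M)$ does not depend on $j$. It equals $Id-\eps(Id-T)+O(\eps^2)$, because $\E[\s_j,[\s_j,x]]=2(x-Tx)$.

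By freeness, $\E\alpha_j(y)=\E\alpha_j(\E y)$ for $y$ in the algebra generated by $M$ and the $\s_l$ with $l\neq j$. Hence $\E\alpha_{j_1}\cdots\alpha_{j_k}=S_\eps^k$ on $L^p(M)$ when the indices are distinct. It follows that
$$\E\Big(\frac1m\sum_{j=1}^m\alpha_j\Big)^k\longrightarrow S_\eps^k\quad\text{on }L^p(M)\text{ as }m\to\infty .$$
Lemma \ref{rota} applies to $\frac1m\sum_j\alpha_j$ on $L^p(N)$. So $S_\eps$ satisfies \eqref{discrete}, and $T$ is $\beta$-admissible.
\end{proof}

\begin{remark}
We have shown that for every $S$ as in Lemma \ref{rota} with $\beta_2(Y)\leq\beta$, the operator $Id-S$ has a bounded calculus for $\theta>\arccos(1/\beta)$, with uniform constants. In this generality the gap to $\frac\pi2$ has the optimal order $1/\beta$.

Indeed, for $|z|<1$, Pytlik and Szwarc \cite{PS} construct a representation $\pi_z$ of $\mathbb F_\infty$ on a Hilbert space, bounded by $K_z=2|1-z^2|/(1-|z|)$, which has $g\mapsto z^{|g|}$ as a coefficient. For the norm $\sup_g\norm{\pi_z(g)y}$ it is isometric, and the $\UMD$ constant is at most $K_z$. Let $S_d$ be the average of $\pi_z$ over $d$ free generators and their inverses. The corresponding coefficient of $S_d^k$ tends to $z^k$ as $d\to\infty$. So a calculus of angle $\theta<\frac\pi2$, uniform in $d$, forces $|\arg(1-z)|\leq\theta$. For $z=1-\eps e^{i\omega}$ we have $K_z\to4/\cos\omega$ as $\eps\to0$. Hence, for $\beta>4$, no angle below $\arccos(4/\beta)$ works.
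\end{remark}

\section{$R$-analyticity}

In this section $M$ is any semifinite von Neumann algebra. We show that the semigroup is $R$-analytic on its whole sector of analyticity. We test square functions against a weight, smooth the weight at each scale, and commute it through the resolvent. The errors are summable because they are controlled by the decay of the norm of the smoothed weight.

Let $2<p<\infty$ and let $r=\frac p{p-2}$ be the exponent conjugate to $\frac p2$. Thus $\frac1p+\frac1{2r}=\frac12$. For a symmetric map $P$ and a positive $u\in L^r(M)$, put
$$\mathcal E_P(u)=\tau\big((u-Pu)u^{r-1}\big).$$

\begin{lemma}\label{commutator}
We have $\mathcal E_P(u)\geq0$, and for every $x\in L^p(M)$
$$\norm{P(xu^{1/2})-P(x)u^{1/2}}_2\leq C_p\,\mathcal E_P(u)^{\frac1{2r}}\norm x_p .$$
\end{lemma}

\begin{proof}
By approximation, assume that $u=\sum\lambda_je_j$ is a finite sum with orthogonal projections $e_j$ of finite trace. Let $e$ be a projection of finite trace dominating the support of $u$. Replacing $M$, $P$, $x$ by $eMe$, $eP(\cdot)e$, $exe$ does not change $\mathcal E_P(u)$, and we can let $e\uparrow1$ at the end. So we may assume that $\tau$ is finite. Put $a=u^{1/2}$ and $b=u^{r/2}$.

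We first check the Stroock--Varopoulos inequality. The numbers $m_{jk}=\tau(P(e_j)e_k)$ are nonnegative and symmetric, and $n_j=\tau(e_j)-\sum_km_{jk}\geq0$. We have
$$\mathcal E_P(u)=\frac12\sum_{j,k}m_{jk}(\lambda_j-\lambda_k)(\lambda_j^{r-1}-\lambda_k^{r-1})+\sum_jn_j\lambda_j^r ,$$
and $\tau((b-Pb)b)$ is given by the same formula with $(\lambda_j^{r/2}-\lambda_k^{r/2})^2$ in the first sum. For $\lambda,\mu\geq0$, the Cauchy--Schwarz inequality gives $(\lambda^{r/2}-\mu^{r/2})^2\leq\frac{r^2}{4(r-1)}(\lambda-\mu)(\lambda^{r-1}-\mu^{r-1})$. Hence
\begin{equation}\label{SV}
0\leq\tau\big((b-Pb)b\big)\leq\frac{r^2}{4(r-1)}\,\mathcal E_P(u).
\end{equation}

Let $\s=\s_1$ be given by Proposition \ref{semi} for $P$. Then $P(xa)-P(x)a=\E(\s x[a,\s])$, so
\begin{equation}\label{holder}
\norm{P(xa)-P(x)a}_2\leq2\norm x_p\norm{[a,\s]}_{2r}.
\end{equation}
The unitary $v=(\s-i)(\s+i)^{-1}$ satisfies $[y,v]=2i(\s+i)^{-1}[y,\s](\s+i)^{-1}$. So $\frac25\norm{[y,\s]}_q\leq\norm{y-v^*yv}_q\leq2\norm{[y,\s]}_q$ for all $y$ and all $q\geq1$. We use the inequality of Birman--Koplienko--Solomyak and Ando,
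$$\norm{b^{1/r}-c^{1/r}}_{2r}^{r}\leq\norm{b-c}_2,\qquad b,c\geq0$$
(see \cite[Lemma 2.1]{Ric} for von Neumann algebras). With $c=v^*bv$ it gives
$$\norm{[a,\s]}_{2r}^{2r}\leq C_p\norm{[b,\s]}_2^2=2C_p\big(\tau(b^2P(1))-\tau(P(b)b)\big)\leq2C_p\,\tau\big((b-Pb)b\big).$$
Combine this with \eqref{SV} and \eqref{holder}.
\end{proof}

Write $A$ for the negative generator on any of the spaces $L^q(M)$, and put $\Phi(z)=z(z-A)^{-1}$.

\begin{prop}\label{column}
Let $2<p<\infty$ and $\omega(A_p)<\theta<\pi$. There is a constant $C$ such that for every $\zeta\notin\Sigma_\theta$ with $\frac12\leq|\zeta|\leq4$ and every finitely supported family $(x_k)_{k\in\mathbb Z}$ in $L^p(M)$,
$$\Bnorm{\sum_k|\Phi(2^{-k}\zeta)x_k|^2}_{p/2}\leq C\Bnorm{\sum_k|x_k|^2}_{p/2}.$$
\end{prop}

\begin{proof}
Fix a positive $w\in L^r(M)$ with $\norm w_r\leq1$. By duality it suffices to estimate $\sum_k\tau(|\Phi(2^{-k}\zeta)x_k|^2w)$.

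\emph{Smoothing the weight.} The maps $P_t=(Id+tA)^{-1}=\int_0^\infty e^{-h}T_{th}\,dh$ are symmetric. Put $u_t=P_tw$. The maximal inequality of Junge and Xu \cite[Section 5]{JX} gives a positive $W\in L^r(M)$ with $\norm W_r\leq C_p$ and $T_tw\leq W$ for all $t$. Hence $u_t\leq W$.

We have $t\frac d{dt}u_t=-(Id-P_t)u_t$. Differentiating the norm gives $-t\frac d{dt}\norm{u_t}_r^r=r\,\mathcal E_{P_t}(u_t)$, and therefore
$$\int_0^\infty\mathcal E_{P_t}(u_t)\frac{dt}t\leq\frac1r .$$
So we can choose $t_k\in[2^k,2^{k+1}]$ such that the numbers $\delta_k=\mathcal E_{P_{t_k}}(u_{t_k})^{1/2r}$ satisfy
\begin{equation}\label{delta}
\sum_k\delta_k^{2r}\leq\frac1{r\log2}.
\end{equation}

\emph{One scale.} Fix $k$ and write $P=P_{t_k}$, $a=u_{t_k}^{1/2}$, $\lambda=2^{-k}t_k\zeta$ and $\kappa=1+\lambda$. Then $\lambda\notin\Sigma_\theta$ and $\frac12\leq|\lambda|\leq8$. Put $R=(\lambda-t_kA)^{-1}$ and $S=Id-\kappa R$. These operators are bounded on $L^p(M)$ by the choice of $\theta$, and on $L^2(M)$ by the spectral theorem, uniformly in $k$ and $\zeta$. The resolvent identity $R+P=\kappa PR$ gives
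$$S=(Id-\kappa P)^{-1},\qquad\Phi(2^{-k}\zeta)=\lambda R=-\lambda PS .$$
Let $y=Sx_k$. The Kadison--Schwarz inequality and the symmetry of $P$ give
$$\tau\big(|\Phi(2^{-k}\zeta)x_k|^2w\big)\leq64\,\tau\big(P(|y|^2)w\big)=64\norm{ya}_2^2 .$$
Since $y-\kappa Py=x_k$, we have the following identity in $L^2(M)$:
$$(Id-\kappa P)(ya)=x_ka-\kappa\big(P(ya)-P(y)a\big).$$
Apply $S$ on $L^2(M)$, then Lemma \ref{commutator} and the bound $\norm y_p\leq C\norm{x_k}_p$. We obtain
$$\norm{ya}_2^2\leq C\big(\norm{x_ka}_2^2+\delta_k^2\norm{x_k}_p^2\big)\leq C\big(\tau(|x_k|^2W)+\delta_k^2\norm{x_k}_p^2\big).$$

\emph{Summation.} By H\"older's inequality,
$$\sum_k\tau\big(|\Phi(2^{-k}\zeta)x_k|^2w\big)\leq C\norm W_r\Bnorm{\sum_k|x_k|^2}_{p/2}+C\Big(\sum_k\delta_k^{2r}\Big)^{\frac1r}\Big(\sum_k\norm{x_k}_p^p\Big)^{\frac2p}.$$
Since $p\geq2$, we have $\sum_k\norm{x_k}_p^p\leq\norm{\sum_k|x_k|^2}_{p/2}^{p/2}$. Together with \eqref{delta}, this completes the proof.
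\end{proof}

We recall Kriegler's bound \cite{Kri}, with its reduction to the commutative case.

\begin{lemma}\label{kriegler}
For $1<p<\infty$ we have $\omega(A_p)\leq\sigma_p$.
\end{lemma}

\begin{proof}
Let $P$ be symmetric. Let $x=v|x|$, where $|x|=\sum\lambda_je_j$ is a finite sum with $\lambda_j>0$ and orthogonal projections $e_j$ of finite trace. Put $v_j=ve_j$, $f_j=v_jv_j^*$ and $c_{jk}=\tau(P(v_j)v_k^*)$. For $|\eta|=1$ the matrices
$$\begin{pmatrix}P(f_j)&P(v_j)\\P(v_j)^*&P(e_j)\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}f_k&\eta v_k\\\bar\eta v_k^*&e_k\end{pmatrix}$$
are positive. The trace of their product is nonnegative, so $2|c_{jk}|\leq\tau(P(f_j)f_k)+\tau(P(e_j)e_k)$. Thus $(c_{jk})$ is Hermitian and $\sum_j|c_{jk}|\leq\tau(e_k)$. It is therefore the form of a selfadjoint $L^\infty$-contraction on the finite measure space with weights $\tau(e_j)$.

By \cite[Theorem 1]{HKV}, the $L^p$ numerical range of the negative generator of a symmetric contraction semigroup lies in $\overline{\Sigma_{\sigma_p}}$ (read as $\R_+$ if $p=2$). So this sector contains
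$$\tau\big((x-Px)|x|^{p-1}v^*\big)=\sum_j\tau(e_j)\lambda_j^p-\sum_{j,k}c_{jk}\lambda_j\lambda_k^{p-1}.$$
By density the same holds for all $x\in L^p(M)$. Take $P=T_h$, divide by $h$ and let $h\to0$. The numerical range of the $m$-accretive operator $A_p$ then lies in $\overline{\Sigma_{\sigma_p}}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
The case $p=2$ is the spectral theorem. By duality we may assume $p>2$. Let $\omega(A_p)<\theta<\theta'<\pi$.

Since $(\Phi(z)x)^*=\Phi(\bar z)x^*$, Proposition \ref{column} also holds with $|x^*|^2$ in place of $|x|^2$. The noncommutative Khintchine inequalities \cite{PiX} then give, for independent signs $\eps_k$,
$$\E\Bnorm{\sum_k\eps_k\Phi(2^{-k}\zeta)x_k}_p\leq C\,\E\Bnorm{\sum_k\eps_kx_k}_p .$$
Repeated indices can be allowed: group the terms with the same index and multiply each group by a new independent sign. So the set $\{\Phi(2^{-k}\zeta):k\in\mathbb Z\}$ is $R$-bounded, uniformly for $\zeta$ in the closure of $D=\{\zeta\notin\overline{\Sigma_\theta}:\frac12<|\zeta|<4\}$.

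For $z\notin\Sigma_{\theta'}$ with $1\leq|z|\leq2$, Cauchy's formula reads
$$\Phi(2^{-k}z)=\frac1{2\pi i}\int_{\partial D}\frac{\Phi(2^{-k}\zeta)}{\zeta-z}\,d\zeta ,$$
and $|\zeta-z|$ is bounded below. By Kahane's contraction principle, $\{\Phi(z):z\neq0,\ z\notin\Sigma_{\theta'}\}$ is $R$-bounded. Hence $\omega_R(A_p)=\omega(A_p)$.

Proposition \ref{scalar} and Theorem \ref{known} now give $\oH(A_p)=\omega(A_p)$, and Lemma \ref{kriegler} bounds this angle by $\sigma_p$. For complete boundedness, apply the result to $Id\ot T_t$ on $B(\ell^2)\otvn M$.
\end{proof}

\section{Applications and examples}

By Theorem \ref{known}, the semigroups in Theorems \ref{main} and \ref{comm} are $R$-analytic. They therefore have maximal regularity \cite{KW}. We next give two further cases with the optimal angle.

\begin{cor}
Let $1<p<\infty$ and $\theta>\sigma_p$. The negative generator has a completely bounded $H^\infty(\Sigma_\theta)$ calculus in both of the following cases.
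\begin{enumerate}
\item On $L^p(M,OH(I))$, for a completely positive diffusion semigroup on a hyperfinite semifinite $M$.
\item On the Haagerup space $L^p(M)$, for a $w^*$-continuous semigroup of selfadjoint Markov maps on any von Neumann algebra with a normal faithful state.
\end{enumerate}
\end{cor}

\begin{proof}
1. Let $C_p$ and $R_p$ be the column and row subspaces of $S^p_I$. Then $OH(I)=(C_p,R_p)_{1/2}$, so $L^p(M,OH(I))=(L^p(M,C_p),L^p(M,R_p))_{1/2}$ by \cite{Pis}. Both endpoints are invariant subspaces of $L^p(B(\ell^2_I)\otvn M)$. Apply Theorem \ref{optimal} and interpolate.

2. We use Haagerup's reduction \cite[Sections 2--4]{HJX}, as in \cite[Section 7]{JX}. It embeds $L^p(M)$ completely isometrically in a space $L^p(\mathcal R)$ to which the semigroup extends. This space is the closure of an increasing union of invariant subspaces $L^p(\mathcal R_n)$, where each $\mathcal R_n$ has a finite trace. On $\mathcal R_n$ the extension is a completely positive diffusion semigroup. Theorem \ref{optimal}, applied to $\bigoplus_n\mathcal R_n$, gives resolvent and calculus bounds independent of $n$. They pass to $L^p(\mathcal R)$ by density, and then to $L^p(M)$.
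\end{proof}

\paragraph{Fourier and Schur multipliers.}
Theorem \ref{optimal} applies to every semigroup of selfadjoint unital completely positive Fourier multipliers on a discrete group, and to every such semigroup of Schur multipliers. For amenable groups and for Schur multipliers, part 1 of Theorem \ref{main} allows any $E$ such that $S^p(E)$ is $\UMD$.

\paragraph{Free Poisson and $q$-Ornstein--Uhlenbeck semigroups.}
Theorem \ref{optimal} gives the angle $\sigma_p$ for these semigroups. They are $\QWEP$-dilatable according to \cite[Section 5]{Arh1}, so part 2 of Theorem \ref{main} applies to them as well.

\paragraph{A semigroup whose two angles differ.}
The equality in Theorem \ref{optimal} has no general vector valued version.

\begin{prop}
There is a symmetric Markov semigroup on a probability space $\Omega$ whose negative generator $A$ satisfies $\omega(A)=0<\oH(A)<\frac\pi2$ on $L^2(\Omega;\ell^q)$, for every $1<q<\infty$ with $q\neq2$.
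\end{prop}

\begin{proof}
Fix $0<\rho<1$ and let $\mu(j)=(1-\rho)\rho^j$ for $j\geq0$. Put
$$Bf(j)=\rho\big(f(j)-f(j+1)\big)+1_{j\geq1}\big(f(j)-f(j-1)\big).$$
Then $-B$ generates a symmetric Markov semigroup, and $\norm B\leq4$ on $L^2(\mu;X)$ for every Banach space $X$.

Conjugation by $\mu^{1/2}$ turns $B$ into a selfadjoint tridiagonal matrix on $\ell^2$ with essential spectrum $[(1-\sqrt\rho)^2,(1+\sqrt\rho)^2]$. So $0$ is an isolated eigenvalue, and its eigenfunctions are the constants. The entries of the resolvent of a band matrix decay exponentially away from the diagonal \cite{DMS}. Hence the resolvent extends to $L^2(\mu;X)$, with bounds independent of $X$. In particular, on the mean zero part of $L^2(\mu;X)$, the spectrum of $B$ lies in a fixed interval $[c,4]$ with $c>0$.

Let $\Omega$ be the product of countably many copies of $\mu$. Let $A=\sum_{k\geq1}\Lambda_kB_k$ be the negative generator of the product semigroup, where $\Lambda_k=2^{k^2}$ and $B_k$ acts on the $k$th coordinate. Let $\E_k$ be the conditional expectation onto the first $k$ coordinates, and $\Delta_k=\E_k-\E_{k-1}$.

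On $\Ran\Delta_k\subset L^2(\Omega;X)$ we have $A=\Lambda_k(B_k+V_k)$, where $V_k=\sum_{j<k}\Lambda_k^{-1}\Lambda_jB_j$ and $\norm{V_k}\to0$. The $B_j$ commute, so $B_k+V_k$ has its spectrum in $[c,\infty)$. Thus, for each $\theta>0$ and all $\lambda\notin\overline{\Sigma_\theta}$,
$$\norm{(\lambda-A)^{-1}\Delta_k}\leq\frac{C_\theta}{|\lambda|+\Lambda_k}.$$
This follows by perturbation for large $k$, and from the location of the spectrum for the remaining $k$. Let $m$ be the number of indices with $\Lambda_k\leq|\lambda|$. On functions of finitely many coordinates, which form a core,
$$\lambda(\lambda-A)^{-1}=\E_m+\sum_{k\leq m}A(\lambda-A)^{-1}\Delta_k+\sum_{k>m}\lambda(\lambda-A)^{-1}\Delta_k .$$
Both sums are bounded by lacunarity. Hence $\omega(A)=0$ on $L^2(\Omega;X)$ for every $X$.

Now take $X=\ell^q$, with basis $(e_k)$. Theorem \ref{comm} gives $\oH(A)<\frac\pi2$. Put $z=i\rho^{-1/q}$ and
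$$\lambda=\rho(1-z)+1-z^{-1}=1+\rho+i(\rho^{1/q}-\rho^{1-1/q}).$$
This number is not real, since $q\neq2$. Suppose that $\oH(A)<|\arg\lambda|$. By Theorem \ref{known}, the operators $\Lambda_k(\Lambda_k\lambda-A)^{-1}$ form an $R$-bounded set. For finitely supported $f$ and $g=(\lambda-B)f$, the $k$th operator sends $g(\omega_k)e_k$ to $f(\omega_k)e_k$, where $\omega_k$ is the $k$th coordinate. So
$$\Bnorm{\Big(\frac1n\sum_{k=1}^n|f(\omega_k)|^q\Big)^{\frac1q}}_{L^2(\Omega)}\leq C\Bnorm{\Big(\frac1n\sum_{k=1}^n|g(\omega_k)|^q\Big)^{\frac1q}}_{L^2(\Omega)}.$$
The law of large numbers gives $\norm f_{L^q(\mu)}\leq C\norm{(\lambda-B)f}_{L^q(\mu)}$. For $f(j)=z^j1_{[N,2N]}(j)$, the left side is of order $N^{1/q}$ and the right side stays bounded. This contradiction shows that $\oH(A)\geq|\arg\lambda|>0$.
\end{proof}

\end{document}
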